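\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cf}{cf}
\newcommand{\res}{\mathord{\upharpoonright}}

\title{Dowker filters without forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\kappa^+$ carries a Dowker filter whenever $\kappa$ is regular and uncountable and $2^\kappa=\kappa^+$.
This gives a short proof of a theorem of Garti and Hayut.
Dowker filters transfer to all larger cardinals, so successors of singular cardinals of any cofinality are covered too.
A second construction gives a Dowker filter over $\beth_{\omega_2}$ in ZFC.
\end{abstract}

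\maketitle

\section{Introduction}

Consider a mapping $f:\lambda\rightarrow\mathcal{P}(\lambda)$, where $\lambda$ is an infinite cardinal.
Two distinct ordinals $\alpha,\beta$ are \emph{linked} by $f$ if $\alpha\in f(\beta)$ and $\beta\in f(\alpha)$.
The mapping is \emph{anti-free} if it links some pair, and it \emph{codes} a coloring $e\in{}^\lambda 2$ if every pair that it links is monochromatic.

Now require the values of $f$ to lie in a filter $\mathscr{F}$.
It is easy to make all such mappings anti-free, by taking $\mathscr{F}=\{\lambda\}$.
It is also easy to code all colorings, by taking an ultrafilter: if $A$ is the color class which belongs to it, put $f(\alpha)=A$ for $\alpha\in A$ and $f(\alpha)=\lambda$ otherwise.

Dowker \cite{Do} asked for one filter which does both, and showed that there is none over $\omega_1$; see also Rudin \cite{Ru}.
Balogh and Gruenhage \cite{BG} proved that such a filter over $\omega_2$ is consistent with ZFC.
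We follow Garti and Hayut \cite{GH} in making uniformity part of the definition.

\begin{definition}
\label{defdowker} Dowker filters. \newline
A filter $\mathscr{F}$ over $\lambda$ is a \emph{Dowker filter} if:
\begin{enumerate}
\item [$(\aleph)$] Every member of $\mathscr{F}$ has size $\lambda$.
\item [$(\beth)$] Every $f:\lambda\rightarrow\mathscr{F}$ is anti-free.
\item [$(\gimel)$] Every $e\in{}^\lambda 2$ is coded by some $f_e:\lambda\rightarrow\mathscr{F}$.
\end{enumerate}
\end{definition}

Cummings and Morgan \cite{CM} showed that $Add(\kappa,\kappa^{++})$ adds a Dowker filter over $\kappa^+$ when $\kappa=\kappa^{<\kappa}>\aleph_0$.
They left the following problem.

\begin{question}
\label{qch} Can $\kappa^+$ carry a Dowker filter while $2^\kappa=\kappa^+$?
\end{question}

Garti and Hayut answered it in \cite[Theorem 2.1]{GH}: if GCH holds and $\kappa=\kappa^{<\kappa}>\aleph_0$, then $Add(\kappa,\kappa^+)$ adds a Dowker filter over $\kappa^+$.
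Their proof works with names and elementary submodels, and ends with a compactness argument which assembles initial segments of colorings into a branch.
We shall see that the equality $2^\kappa=\kappa^+$ already implies the conclusion, by one diagonalization of length $\kappa^+$.
The same paper treats a second problem from \cite{CM}.

\begin{question}
\label{qsing} Can the successor of a strong limit singular cardinal carry a Dowker filter?
\end{question}

By \cite[Theorem 3.1]{GH}, a measurable $\mu$ with $o(\mu)\geq\omega_1$ can be turned into such a singular cardinal.
We derive this from the case of $\omega_2$ and a transfer lemma.
The argument also handles countable cofinality, which was left open in \cite[Question 3.4]{GH}.
Finally, we construct a Dowker filter in ZFC. This answers Dowker's question, restated as \cite[Question 2.3]{GH}.

Several ideas are borrowed.
Generating the filter by sets for which coding is automatic, and proving anti-freeness with the help of a countably complete auxiliary filter, is the plan of \cite{CM} and \cite{GH}, and it goes back to \cite{BG}.
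Our substitute for genericity, Claim \ref{clmdiag}, is a diagonalization of the kind used by Erd\H{o}s, Hajnal and Rado \cite{EHR} for negative partition relations and by Hajnal and Juh\'asz \cite{HJ} for HFD sets.
In the ZFC construction each point is assigned a small piece of a potential counterexample, in the spirit of Balogh \cite{Ba}.

We write ${}^{<\lambda}2$ for the set of binary sequences of length less than $\lambda$, and $x\subseteq e$ when $x$ is an initial segment of $e$.
The poset $Add(\kappa,\lambda)$ adds $\lambda$ Cohen subsets of $\kappa$.
A \emph{tournament} on $\lambda$ is a relation $\to$ such that for distinct $\alpha,\beta$ exactly one of $\alpha\to\beta$, $\beta\to\alpha$ holds.
Both of our constructions have the following form.

\begin{definition}
\label{deftour} The filter of a system of tournaments. \newline
Given a tournament $\to_e$ on $\lambda$ for each $e\in{}^\lambda 2$, let
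\[A_{e,\gamma}=\{\beta<\lambda: e(\beta)=e(\gamma)\text{ or }\gamma\to_e\beta\}\qquad(\gamma<\lambda).\]
The \emph{associated filter} $\mathscr{F}$ consists of the supersets of finite intersections of these sets.
A \emph{support} of $f:\lambda\rightarrow\mathscr{F}$ is a sequence of finite sets $E_\alpha\subseteq{}^\lambda 2$ and $s_\alpha\subseteq\lambda$ such that for every $\alpha<\lambda$,
\[\alpha\in s_\alpha\quad\text{and}\quad f(\alpha)\supseteq\bigcap\{A_{e,\gamma}:e\in E_\alpha,\ \gamma\in s_\alpha\}.\]
\end{definition}

Every $f:\lambda\rightarrow\mathscr{F}$ has a support.
The mapping $\gamma\mapsto A_{e,\gamma}$ codes $e$, since a linked pair with different colors would be oriented both ways by $\to_e$.
Thus $(\gimel)$ always holds. We shall only have to check $(\aleph)$, which implies that $\mathscr{F}$ is proper, and $(\beth)$.
For the latter we use a simple root argument, versions of which appear in \cite{CM} and \cite{GH}.

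\begin{lemma}
\label{lemroot} Let $\mathcal{I}$ be a proper $\sigma$-ideal over $\lambda$, and let $t_\alpha$ be a finite set for each $\alpha<\lambda$.
There are $D\subseteq\lambda$, $D\notin\mathcal{I}$, and a finite set $R$ such that:
\begin{enumerate}
\item [$(a)$] $\{\alpha\in D:x\in t_\alpha\}\in\mathcal{I}$ for every $x\notin R$.
\item [$(b)$] Every $e\in R\cap{}^\lambda 2$ is constant on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$ with $C=\{\alpha:|t_\alpha|=n\}\notin\mathcal{I}$.
Take $R$ of the largest possible size, necessarily at most $n$, for which $C_R=\{\alpha\in C:R\subseteq t_\alpha\}\notin\mathcal{I}$.
By maximality, every subset of $C_R$ satisfies $(a)$.
The colorings in $R$ cut $C_R$ into finitely many pieces. Let $D$ be a piece outside $\mathcal{I}$.
\end{proof}

Section \ref{secch} proves the main theorem and Section \ref{secsing} treats Question \ref{qsing}.
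Section \ref{seczfc} contains the ZFC construction, on which the earlier sections do not depend.

\section{Dowker filters from an instance of the continuum hypothesis}
\label{secch}

The pair $\gamma<\beta$ will be labeled by a finite set of binary sequences, and $\gamma\to_e\beta$ will mean that $e$ extends one of them.
These sequences may be much longer than $\gamma$, so they can tell any prescribed $\kappa$ colorings apart.
This is why no analysis of branches is needed.

\begin{theorem}
\label{thmmain} If $\kappa$ is regular and uncountable and $2^\kappa=\kappa^+$, then $\kappa^+$ carries a Dowker filter. \newline
In particular, if $V$ satisfies GCH, $\kappa=\kappa^{<\kappa}>\aleph_0$ and $G\subseteq Add(\kappa,\kappa^+)$ is generic over $V$, then $\kappa^+$ carries a Dowker filter in $V[G]$.
\end{theorem}

\begin{proof}
The second statement follows from the first.
Indeed, the poset is $\kappa$-closed and $\kappa^+$-cc and has only $\kappa^+$ nice names for subsets of $\kappa$, so in $V[G]$ the cardinal $\kappa$ is regular and $2^\kappa=\kappa^+$.

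Put $\lambda=\kappa^+$ and let $H$ be the set of finite subsets of ${}^{<\lambda}2$.
A \emph{pattern} is a function from a nonempty finite subset of $\lambda$ into $H$.
A \emph{task} is a set of $\kappa$ patterns with pairwise disjoint domains.
Since $2^\kappa=\lambda$, we have $|H|=\lambda^\kappa=\lambda$, so there are $\lambda$ tasks.

\begin{claim}
\label{clmdiag} There are functions $w_\beta:\beta\rightarrow H$, for $\beta<\lambda$, such that:
\begin{enumerate}
\item [$(a)$] For every $a\in[\lambda]^{<\kappa}$ the following set has size $\lambda$:
\[B(a)=\{\beta<\lambda: a\subseteq\beta\text{ and }w_\beta(\gamma)=\{\varnothing\}\text{ for all }\gamma\in a\}.\]
\item [$(b)$] For every task $P$ there is $\delta<\lambda$ such that for every finite $u\subseteq\lambda-\delta$ the following set has size $\kappa$:
\[P[u]=\{p\in P:p\subseteq w_\gamma\text{ for all }\gamma\in u\}.\]
\end{enumerate}
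\end{claim}

\begin{proof}[Proof of the claim]
List the tasks as $(P_\xi:\xi<\lambda)$, and list $[\lambda]^{<\kappa}$ as $(a_\beta:\beta<\lambda)$ with each set occurring $\lambda$ times.
Suppose that $w_\gamma$ has been defined for $\gamma<\beta$.
Let $\mathcal{Q}_\beta$ consist of those sets $P_\xi[u]$, with $\xi<\beta$ and $u\subseteq\beta$ finite, which have size $\kappa$ and whose patterns have domains included in $\beta$.
Then $|\mathcal{Q}_\beta|\leq\kappa$.

If $\mathcal{Q}_\beta$ is nonempty, list it as $(Q_i:i<\kappa)$ with each member occurring $\kappa$ times.
Recursively choose $p_i\in Q_i$ whose domain misses $a_\beta$ and the domains of all $p_j$ for $j<i$.
This is possible because fewer than $\kappa$ ordinals must be avoided, and each of them rules out at most one member of $Q_i$.
Let $w_\beta$ extend all the chosen patterns, if there are any, and take the value $\{\varnothing\}$ everywhere else on $\beta$.

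Now $\beta\in B(a)$ whenever $a_\beta=a\subseteq\beta$, which gives $(a)$.
For $(b)$, let $P=P_\xi$ and take $\delta>\xi$ which includes the domains of all its patterns.
We use induction on $|u|$, starting from $P[\varnothing]=P$.
If $\beta=\max u$, then $P[u-\{\beta\}]\in\mathcal{Q}_\beta$ by the induction hypothesis, so $w_\beta$ extends $\kappa$ of its members.
\end{proof}

For $e\in{}^\lambda 2$ and $\gamma<\beta<\lambda$, let $\gamma\to_e\beta$ if $w_\beta(\gamma)$ contains an initial segment of $e$, and let $\beta\to_e\gamma$ otherwise.
Let $\mathscr{F}$ be the associated filter.
Since $\varnothing$ is an initial segment of every coloring,
\begin{equation}
\label{eqB}
B(a)\subseteq A_{e,\gamma}\quad\text{for all }\gamma\in a\text{ and }e\in{}^\lambda 2.
\end{equation}
So $\mathscr{F}$ is uniform, by part $(a)$ of the claim.
It remains to take $f:\lambda\rightarrow\mathscr{F}$, with a support $(E_\alpha,s_\alpha:\alpha<\lambda)$, and find a linked pair.

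Let $\mathcal{I}$ be the ideal of sets which are disjoint from $B(a)$ for some $a\in[\lambda]^{<\kappa}$.
It is proper and contains the bounded sets. It is $\kappa$-complete, since $B(\bigcup_i a_i)=\bigcap_i B(a_i)$ and $\kappa$ is regular.
Apply Lemma \ref{lemroot} to the sets $t_\alpha=E_\alpha\cup s_\alpha$ to get $D$ and $R$.
We may assume that $D\subseteq B(R\cap\lambda)$, and then $D\cap R=\varnothing$.

We attach a task to each finite $r\subseteq\lambda$.
By Lemma \ref{lemroot}$(a)$ and $\kappa$-completeness, we can recursively choose $\alpha_i\in D\cap B(r)$, for $i<\kappa$, so that the sets $t_{\alpha_i}-R$ are pairwise disjoint.
Take $\eta<\lambda$ such that distinct members of $\bigcup_{i<\kappa}E_{\alpha_i}$ have distinct restrictions to $\eta$.
Define a pattern $p_i$ with domain $s_{\alpha_i}-R$ by
\[p_i(\alpha_i)=\{e\res\eta:e\in E_{\alpha_i}-R\},\qquad p_i(\gamma)=\{\varnothing\}\text{ for }\gamma\neq\alpha_i.\]
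Note that the sets $p_i(\alpha_i)$ are pairwise disjoint subsets of ${}^\eta 2$.
Let $\delta(r)$ be given by part $(b)$ of the claim for the task $\{p_i:i<\kappa\}$.

Choose $\delta<\lambda$ such that $\delta(r)\leq\delta$ for all finite $r\subseteq\delta$, and choose $\beta\in D-\delta$.
Put $r=s_\beta\cap\delta$ and $u=s_\beta-\delta$, so $\beta\in u$, and consider the task attached to this $r$.
For $\kappa$ many $i$ we have $p_i\subseteq w_\gamma$ for all $\gamma\in u$.
Each $e\in E_\beta$ has an initial segment in at most one of the sets $p_i(\alpha_i)$.
Hence there is an $i$ such that, writing $\alpha=\alpha_i$ and $p=p_i$:
\begin{enumerate}
\item [$(i)$] $p\subseteq w_\gamma$, and so $\alpha<\gamma$, for all $\gamma\in u$.
\item [$(ii)$] No member of $E_\beta$ has an initial segment in $p(\alpha)$.
\end{enumerate}
In particular $\alpha<\beta$. We check that this pair is linked.

To see that $\alpha\in f(\beta)$, let $e\in E_\beta$ and $\gamma\in s_\beta$.
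If $\gamma\in r$, then $\alpha\in B(r)\subseteq A_{e,\gamma}$ by \eqref{eqB}.
If $\gamma\in u$, then $w_\gamma(\alpha)=p(\alpha)$ by $(i)$, so $\gamma\to_e\alpha$ by $(ii)$.

To see that $\beta\in f(\alpha)$, let $e\in E_\alpha$ and $\gamma\in s_\alpha$.
If $\gamma\neq\alpha$, then $w_\beta(\gamma)=\{\varnothing\}$, either because $\gamma\in R$ and $\beta\in D$, or because $\gamma\notin R$ and $p\subseteq w_\beta$. So $\gamma\to_e\beta$.
If $\gamma=\alpha$ and $e\notin R$, then $e\res\eta\in p(\alpha)=w_\beta(\alpha)$, so again $\gamma\to_e\beta$.
If $\gamma=\alpha$ and $e\in R$, then $e(\gamma)=e(\beta)$, as $e$ is constant on $D$.
In each case $\beta\in A_{e,\gamma}$.
\end{proof}

\section{Successors of singular cardinals}
\label{secsing}

Singular cardinals need no separate construction, because a Dowker filter can be moved upwards without losing uniformity.
Part $(c)$ below contains \cite[Theorem 3.1]{GH}.
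Its proof uses Magidor's theorem \cite{Ma} that a measurable $\mu$ with $o(\mu)\geq\omega_1$ becomes a strong limit cardinal of cofinality $\omega_1$ in some forcing extension. This serves only to make $\mu$ singular.

\begin{theorem}
\label{thmsing} The following hold.
\begin{enumerate}
\item [$(a)$] If $2^{\aleph_1}=\aleph_2$, then every cardinal $\geq\aleph_2$ carries a Dowker filter.
\item [$(b)$] Let $\mu$ be a strong limit singular cardinal with $\cf(\mu)\leq\omega_1$. In some forcing extension $\mu$ is a strong limit cardinal of the same cofinality, $2^\mu=\mu^+$, and $\mu^+$ carries a Dowker filter.
\item [$(c)$] Let $\mu$ be measurable with $o(\mu)\geq\omega_1$. In some forcing extension $\mu$ is a strong limit cardinal of cofinality $\omega_1$, $2^\mu=\mu^+$, and $\mu^+$ carries a Dowker filter.
\end{enumerate}
\end{theorem}

\begin{proof}
Part $(a)$ follows from Theorem \ref{thmmain} at $\kappa=\omega_1$ and Lemma \ref{lemtransfer} below.

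For $(b)$, force with $Add(\omega_2,1)$.
This poset has size $2^{\aleph_1}<\mu$, adds no $\omega_1$-sequences of ordinals, and forces $2^{\aleph_1}=\aleph_2$.
So $\mu$ remains a strong limit cardinal of the same cofinality.
Then force with $Add(\mu^+,1)$, which adds no $\mu$-sequences of ordinals and forces $2^\mu=\mu^+$.
Apply $(a)$ in the resulting model.

For $(c)$, apply Magidor's theorem and then $(b)$.
\end{proof}

\begin{lemma}
\label{lemtransfer} The transfer lemma. \newline
If $\lambda$ carries a Dowker filter, then so does every cardinal $\mu>\lambda$.
\end{lemma}

\begin{proof}
Let $\mathscr{F}$ be a Dowker filter over $\lambda$.
We first note that $\mathscr{F}$ contains the cofinite sets.
Given $\gamma<\lambda$, let $f:\lambda\rightarrow\mathscr{F}$ code the characteristic function of $\{\gamma\}$, and pick $\beta\in f(\gamma)-\{\gamma\}$. Then $\gamma\notin f(\beta)$, so $\lambda-\{\gamma\}\in\mathscr{F}$.

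Definition \ref{defdowker} does not refer to the ordering of the underlying set.
We may therefore work on the disjoint union $X$ of $\lambda$ and $Y=\mu\times[\lambda]^{<\omega}$, which has size $\mu$.
For $(i,s)\in Y$ let
\[Y(i,s)=\{(j,s')\in Y:i<j,\ s\subseteq s'\}.\]
The sets $A\cup Y(i,s)$, with $A\in\mathscr{F}$ and $(i,s)\in Y$, have size $\mu$ and form a base for a filter $\mathscr{H}$ over $X$.
If $f:X\rightarrow\mathscr{H}$, then $\alpha\mapsto f(\alpha)\cap\lambda$ maps $\lambda$ into $\mathscr{F}$, so $f$ links two members of $\lambda$.

Given $e:X\rightarrow 2$, let $g:\lambda\rightarrow\mathscr{F}$ code $e\res\lambda$, and define $f:X\rightarrow\mathscr{H}$ by
\[f(\alpha)=g(\alpha)\cup Y(0,\{\alpha\}),\qquad f(i,s)=(\lambda-s)\cup Y(i,\varnothing).\]
Two points $(i,s),(j,s')$ of $Y$ are not linked, since that would require $i<j<i$.
Nor are $\alpha\in\lambda$ and $(i,s)\in Y$, since that would require $\alpha\in s$ and $\alpha\notin s$.
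So every pair linked by $f$ is linked by $g$, and $f$ codes $e$.
\end{proof}

Together with Dowker's theorem on $\omega_1$, part $(a)$ shows that under GCH an uncountable cardinal carries a Dowker filter exactly when it is at least $\aleph_2$.
In particular, Question \ref{qsing} has a positive answer for every cofinality, and no large cardinals are needed.

\section{Dowker filters in ZFC}
\label{seczfc}

The hypothesis $2^\kappa=\kappa^+$ allowed each ordinal to take care of all the earlier tasks.
Over a strong limit cardinal we can instead give each ordinal a single bounded task.
Nonstationary ideals then prevent different tasks from interfering with each other.

\begin{theorem}
\label{thmzfc} Every cardinal $\geq\beth_{\omega_2}$ carries a Dowker filter.
\end{theorem}

\begin{proof}
By Lemma \ref{lemtransfer} it suffices to consider $\lambda=\beth_{\omega_2}$.
For $\xi<\omega_2$ put
\[\theta_\xi=\beth_{\xi+3},\qquad\kappa_\xi=\theta_\xi^+,\qquad S_\xi=\{\alpha:\theta_\xi<\alpha<\kappa_\xi,\ \cf(\alpha)=\omega_3\}.\]
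Then $\theta_\xi^{\aleph_2}=\theta_\xi$, the set $S_\xi$ is stationary in $\kappa_\xi$, and $\kappa_\xi\leq\theta_\zeta$ for $\xi<\zeta$.
Each $S_\xi$ splits into $\kappa_\xi$ stationary sets.
So there are $\ell:\lambda\rightarrow\omega_1$ and $c:\lambda\rightarrow\lambda$ such that
\[\{\alpha\in S_\xi:\ell(\alpha)=i,\ c(\alpha)=\nu\}\]
is stationary in $\kappa_\xi$ whenever $\xi<\omega_2$, $i<\omega_1$ and $\nu<\kappa_\xi$.

Call $N\subseteq\lambda$ \emph{thin} if $N\cap S_\xi$ is nonstationary in $\kappa_\xi$ for every $\xi$.
Singletons are thin, and a union of $\aleph_1$ thin sets is thin.
Let $\mathcal{J}$ be the $\sigma$-ideal of all $N\subseteq\lambda$ such that $\{\alpha\in N:\ell(\alpha)\geq i\}$ is thin for some $i<\omega_1$.

A \emph{rule} is a set $W\subseteq\eta\times{}^{\leq\eta}2$, for some $\eta<\lambda$, such that
\[W[e]=\{\gamma:(\gamma,x)\in W\text{ for some }x\subseteq e\}\in\mathcal{J}\quad\text{for every }e\in{}^\lambda 2.\]
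A countable union of rules is a rule.
As $\lambda$ is a strong limit, we can list the rules as $(W^\nu:\nu<\lambda)$.
For $\beta<\lambda$ and a rule $W$ put
\[W_\beta=\{(\gamma,x)\in W^{c(\beta)}:\gamma<\beta\},\qquad B(W)=\{\beta<\lambda:W\subseteq W_\beta\}.\]
If $\xi$ is large enough, then $B(W^\nu)$ includes $\{\beta\in S_\xi:c(\beta)=\nu\}$. Hence $B(W)\notin\mathcal{J}$ for every rule $W$.

For $e\in{}^\lambda 2$ and $\gamma<\beta<\lambda$, let $\gamma\to_e\beta$ if $\ell(\gamma)<\ell(\beta)$ or $\gamma\in W_\beta[e]$, and let $\beta\to_e\gamma$ otherwise.
Let $\mathscr{F}$ be the associated filter.
Considering the cases $\beta>\gamma$ and $\beta<\gamma$, we see that
\[\lambda-A_{e,\gamma}\subseteq\{\beta:\ell(\beta)\leq\ell(\gamma)\}\cup W_\gamma[e]\in\mathcal{J}.\]
So every member of $\mathscr{F}$ has its complement in $\mathcal{J}$.
It therefore meets each $S_\xi$ in a stationary set, and has size $\lambda$.

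Let $f:\lambda\rightarrow\mathscr{F}$ have support $(E_\alpha,s_\alpha:\alpha<\lambda)$.
The sets $N\subseteq\lambda$ with $N\cap B(W)\in\mathcal{J}$ for some rule $W$ form a proper $\sigma$-ideal $\mathcal{I}\supseteq\mathcal{J}$.
Apply Lemma \ref{lemroot} to $\mathcal{I}$ and the sets $t_\alpha=E_\alpha$ to get $D$ and $R$.

By recursion on $i<\omega_1$ we choose $Z_i\subseteq D$, a finite $R_i\subseteq{}^\lambda 2$ and $\eta_i<\lambda$.
At stage $i$ let
\[D_i=\{\alpha\in D:\ell(\alpha)\geq i\text{ and }E_\alpha\cap R_j\subseteq R\text{ for all }j<i\}.\]
We have removed from $D$ only countably many members of $\mathcal{I}$.
So $D_i\notin\mathcal{I}$, and $D_i\cap S_\xi$ is stationary in $\kappa_\xi$ for some $\xi$.
Lemma \ref{lemthin} below gives a stationary $Z_i\subseteq D_i\cap S_\xi$, together with $R_i$ and $\eta_i$, such that:
\begin{enumerate}
\item [$(a)$] $\ell$ is constant on $Z_i$.
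\item [$(b)$] $s_\alpha\subseteq\eta_i$ and $R_i\subseteq E_\alpha$ for every $\alpha\in Z_i$.
\item [$(c)$] The sets $\{e\res\eta_i:e\in E_\alpha-R_i\}$, for $\alpha\in Z_i$, are pairwise disjoint.
\item [$(d)$] $N_i=\bigcup\{s_\alpha-\{\alpha\}:\alpha\in Z_i\}$ is thin.
\end{enumerate}
By $(b)$ and the definition of $D_i$, the sets $R_i-R$ are pairwise disjoint.
The set $N=\bigcup_{i<\omega_1}N_i$ is thin.
The set $Z=\bigcup_{i<\omega_1}Z_i$ is not in $\mathcal{J}$, because $Z_i$ is not thin and $\ell\geq i$ on $Z_i$.

Since $\cf(\lambda)=\omega_2$, there is $\eta<\lambda$ above every $\eta_i$ such that distinct members of $\bigcup_{i<\omega_1}R_i$ have distinct restrictions to $\eta$.
We claim that
\[W=(N\times\{\varnothing\})\cup\{(\alpha,e\res\eta):\alpha\in Z,\ e\in E_\alpha-R\}\]
is a rule. It is included in $\eta\times{}^{\leq\eta}2$ by $(b)$.
Fix $d\in{}^\lambda 2$, and suppose that $\alpha\in Z_i$, $e\in E_\alpha-R$ and $e\res\eta=d\res\eta$.
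If $e\in R_i$, then $d$ determines $i$, by the choice of $\eta$ and the disjointness of the sets $R_i-R$.
If $e\notin R_i$, then $d$ and $i$ determine $\alpha$, by $(c)$.
So $W[d]$ is covered by $N$, a single $Z_i$, and at most $\aleph_1$ further points.
Each $Z_i$ is in $\mathcal{J}$ by $(a)$, whence $W[d]\in\mathcal{J}$.

As $D\notin\mathcal{I}$, we can choose $\beta\in D\cap B(W)$.
As $Z\notin\mathcal{J}$ and $\lambda-f(\beta)\in\mathcal{J}$, we can choose $\alpha\in Z\cap f(\beta)$ with $\alpha\neq\beta$.
Let $e\in E_\alpha$ and $\gamma\in s_\alpha$.
If $\gamma\neq\alpha$ or $e\notin R$, then $\gamma\in W[e]\subseteq W_\beta[e]$, so $\gamma<\beta$ and $\gamma\to_e\beta$.
Otherwise $e(\gamma)=e(\alpha)=e(\beta)$, since $e$ is constant on $D$.
Thus $\beta\in f(\alpha)$, and $f$ links $\alpha$ and $\beta$.
\end{proof}

The remaining lemma is the pressing-down form of the $\Delta$-system argument of Erd\H{o}s and Rado \cite{ER}.
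We keep the notation of the preceding proof.

\begin{lemma}
\label{lemthin} The thinning lemma. \newline
Let $Y\subseteq S_\xi$ be stationary in $\kappa_\xi$.
There are a stationary $Z'\subseteq Y$, a finite $R'\subseteq{}^\lambda 2$ and $\eta'<\lambda$ which satisfy $(a)$--$(d)$ in place of $Z_i,R_i,\eta_i$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_\xi$ and $\kappa=\kappa_\xi$. For $\alpha<\kappa$ put
\[x_\alpha=\{e\res\theta_\zeta:e\in E_\alpha,\ \zeta<\omega_2\},\qquad U_\alpha=\bigcup_{\alpha'<\alpha}x_{\alpha'}.\]
Then $|x_\alpha|\leq\aleph_2$ and $|U_\alpha|\leq\theta$.
Each $\alpha\in Y$ has cofinality $\omega_3$, so there is $h(\alpha)<\alpha$ with $x_\alpha\cap U_\alpha\subseteq U_{h(\alpha)}$ and $s_\alpha\cap\alpha\subseteq h(\alpha)$.
By Fodor's lemma we may assume that $h$ is constant on $Y$.
Since $\theta^{\aleph_2}=\theta$, we may shrink $Y$ further so that $x_\alpha\cap U_\alpha=b$ and $s_\alpha\cap\alpha=r$ are independent of $\alpha\in Y$.

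Let $R'$ be the set of all $e\in{}^\lambda 2$ such that $e\res\theta_\zeta\in b$ for every $\zeta<\omega_2$.
Fix $\alpha\in Y$.
If $e\notin E_\alpha$, then $e\res\theta_\zeta\notin x_\alpha$ for large $\zeta$, as $E_\alpha$ is finite. So $R'\subseteq E_\alpha$.
If $e\in E_\alpha-R'$, then $e\res\theta_\zeta\notin U_\alpha$ for some $\zeta$, and hence for all larger $\zeta$.
We can therefore choose $\zeta(\alpha)<\omega_2$ such that $s_\alpha\subseteq\theta_{\zeta(\alpha)}$ and $e\res\theta_{\zeta(\alpha)}\notin U_\alpha$ for all $e\in E_\alpha-R'$.

Take a stationary $Z'\subseteq Y$ on which both $\ell(\alpha)$ and $\zeta(\alpha)$ are constant, and let $\eta'$ be the common value of $\theta_{\zeta(\alpha)}$.
Then $(a)$ and $(b)$ hold. So does $(c)$, because $x_{\alpha'}\subseteq U_\alpha$ for $\alpha'<\alpha$.

For $(d)$, let $N'=\bigcup\{s_\alpha-\{\alpha\}:\alpha\in Z'\}$, and let $C$ be the club of all $\delta<\kappa$ such that $s_\alpha\cap\kappa\subseteq\delta$ for every $\alpha<\delta$.
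Any member of $s_\alpha$ above $\alpha$ lies outside $C$, so $N'\cap C\subseteq r$. Hence $N'\cap S_\xi$ is nonstationary.
For $\zeta<\xi$ we have $N'\cap S_\zeta\subseteq N'\cap\theta\subseteq r$.
For $\zeta>\xi$ we have $|N'|\leq\kappa<\kappa_\zeta$.
Thus $N'$ is thin.
\end{proof}

The least cardinal carrying a Dowker filter therefore lies between $\aleph_2$ and $\beth_{\omega_2}$, and it equals $\aleph_2$ when $2^{\aleph_1}=\aleph_2$.
Our methods do not decide the following.

\begin{question}
\label{qomega2} Is it provable in ZFC that $\omega_2$ carries a Dowker filter?
\end{question}

\end{document}
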